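\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\E}{\mathbb{E}}

\begin{document}
\title{\bf\Large The leading constant in the even cycle theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The even cycle theorem states that $\ex(n,C_{2k})=O(n^{1+1/k})$, and Naor and Verstra\"ete proved its analogue for $m$ by $n$ bipartite graphs. The best constant in the bipartite theorem has been known only for the quadrilateral and the hexagon. We prove a bound for every $k$ that determines this constant for $C_{10}$ and $C_{14}$. For example, $\ex(m,4m,C_{10})=(4+o(1))m^{6/5}$.

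For general graphs we show that $\ex(n,C_{2k})\le\left(\frac12\sqrt{k-1}+o(1)\right)n^{1+1/k}$, which removes the logarithmic factor from the bounds of Bukh--Jiang and He. We also lower the constant of F\"uredi, Naor and Verstra\"ete for the hexagon from $0.6272$ to $0.6092$. The proofs combine degree regularization (for general graphs, a version of the $p$-norm regularization of Gao, Liu, Ma and Pikhurko) with a sharp bound on the number of typical paths between two vertices of a $C_{2k}$-free graph.
\end{abstract}

\section{Introduction}
We identify a graph $G$ with its edge set, so that $|G|$ is its number of edges. The \textbf{Tur\'an number} $\ex(n,F)$ is the largest number of edges in an $n$-vertex graph with no copy of $F$. The \textbf{bipartite Tur\'an number} $\ex(m,n,F)$ is the same maximum over bipartite graphs with parts of sizes $m$ and $n$. For a real number $p\ge1$, the \textbf{$p$-norm} of $G$ is
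\begin{align*}
\norm{G}_p\coloneqq\sum_{v\in V(G)}d_G^p(v),
\end{align*}
and $\ex_p(n,F)$ denotes its maximum over $F$-free graphs on $n$ vertices.

The even cycle theorem of Erd\H{o}s and Bondy--Simonovits~\cite{BS74} gives $\ex(n,C_{2k})\le100k\,n^{1+1/k}$. The coefficient of $n^{1+1/k}$ was reduced to $8(k-1)$ by Verstra\"ete~\cite{Ver00}, to $k-1$ by Pikhurko~\cite{Pik12}, to $80\sqrt{k}\log k$ by Bukh--Jiang~\cite{BJ17}, and to $16\sqrt{5k\log k}$ by He~\cite{He21}. Erd\H{o}s--Simonovits~\cite{ES82} conjectured that its true value is $1/2$. This was disproved for $k=5$ by Lazebnik--Ustimenko--Woldar~\cite{LUW94}, and for $k=3$ by F\"uredi--Naor--Verstra\"ete~\cite{FNV06}. See~\cite{FS13} for a survey.

For bipartite graphs, let
\begin{align*}
\Psi_k(m,n)\coloneqq
\begin{cases}
(mn)^{\frac{k+1}{2k}}, & \text{if $k$ is odd},\\
m^{\frac{k+2}{2k}}n^{\frac12}, & \text{if $k$ is even}.
\end{cases}
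\end{align*}
For $m\le n$, this is the main term of the Moore bound for bipartite graphs of girth greater than $2k$ (see Hoory~\cite{Hoo02}). Naor--Verstra\"ete~\cite{NV05} proved that
\begin{align}\label{equ:NV}
\ex(m,n,C_{2k})\le(2k-3)\left(\Psi_k(m,n)+m+n\right).
\end{align}
The best coefficient of $\Psi_k$ is $1$ for $k=2$, and it was shown in~\cite{FNV06} to be $2^{1/3}$ for $k=3$. To our knowledge, it has not been determined for any longer cycle.

A $C_{2k}$-free graph can exceed the Moore bound because vertices on one side may be cloned.

\begin{fact}[\cite{LUW94}]\label{FACT:clone}
If $B$ is an $m$ by $n$ bipartite graph of girth greater than $2k$, then $\ex(m,(k-1)n,C_{2k})\ge(k-1)|B|$.
\end{fact}

Observe that $(k-1)\Psi_k(m,n)=c_k\Psi_k(m,(k-1)n)$, where
\begin{align*}
c_k\coloneqq(k-1)^{\lfloor k/2\rfloor/k}\le\sqrt{k-1}.
\end{align*}
Thus cloning gains a factor of $c_k$. Our first theorem says that no construction exceeds the Moore bound by a larger factor.

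\begin{theorem}\label{THM:bipartite}
For every integer $k\ge3$ and every $\varepsilon>0$, there is a constant $C$ such that for all $m,n\ge1$,
\begin{align*}
\ex(m,n,C_{2k})\le(c_k+\varepsilon)\Psi_k(m,n)+C(m+n).
\end{align*}
The constant $c_k$ is best possible for $k\in\{3,5,7\}$. Moreover, as $m\to\infty$,
\begin{align*}
\ex(m,4m,C_{10})=(4+o(1))m^{6/5}.
\end{align*}
\end{theorem}

The same constant works for general graphs. We state this for all $p$ below the threshold $\frac{k}{k-1}$, beyond which star-like graphs have larger $p$-norm~\cite{FK06,GLMP}.

\begin{theorem}\label{THM:general}
Let $k\ge3$ be an integer and let $1\le p<\frac{k}{k-1}$. Then
\begin{align*}
\ex_p(n,C_{2k})\le\left(c_k^p+o(1)\right)n^{1+p/k}.
\end{align*}
In particular, $\ex(n,C_{2k})\le\left(\frac{c_k}{2}+o(1)\right)n^{1+1/k}\le\left(\frac{\sqrt{k-1}}{2}+o(1)\right)n^{1+1/k}$.
\end{theorem}

\noindent\textbf{Remarks.}
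\begin{itemize}
\item Theorem~\ref{THM:general} improves the bounds listed above for every $k\ge4$. The coefficient drops from $3$ to $0.867$ for $C_8$, and from $4$ to $0.871$ for $C_{10}$. For $C_{10}$, the construction in~\cite{LUW94} gives a lower bound of $0.579$.
\item We do not claim that Theorem~\ref{THM:general} is tight, and even its exponent is known to be correct only for $k\in\{3,5\}$. However, suppose that $k$ is odd and that the Moore bound is asymptotically attained with parts of sizes $\frac n2$ and $\frac{n}{2(k-1)}$. Then Fact~\ref{FACT:clone} gives the coefficient $2^{-1/k}c_k/2$. So an improvement of our bound on $\ex(n,C_{2k})$ by a factor larger than $2^{1/k}$ would improve the main term of the Moore bound.
\end{itemize}

For the hexagon, it was proved in~\cite{FNV06} that $\ex(n,C_6)\le0.6272\,n^{4/3}$ for large $n$, and that $\ex(n,C_6)\ge0.5338\,n^{4/3}$ for infinitely many $n$. The upper bound is slightly better than Theorem~\ref{THM:general}, but a weighted form of our argument improves it too.

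\begin{theorem}\label{THM:hexagon}
We have $\ex(n,C_6)\le(\lambda+o(1))n^{4/3}$, where $\lambda\coloneqq\frac12\left(2^{1/5}+2^{-3/5}\right)^{1/3}<0.6092$.
\end{theorem}

For general graphs, we adapt a lemma and use a walk inequality from the work of Gao--Liu--Ma--Pikhurko~\cite{GLMP}. Refining the regularization theorem of Erd\H{o}s--Simonovits, they showed that below the threshold one can bound the maximum degree while changing the leading constant by an arbitrarily small amount. They also used the $p$-norm to bound the number of walks of length $k$ from below, and compared this number with the number of pairs of vertices. That comparison needs all of $C_4,\ldots,C_{2k}$ to be forbidden. For the hexagon one can reduce to this case by deleting half of the edges~\cite{FNV06}. For the decagon no such reduction exists, as Conlon--Mulrenin--Pohoata~\cite{CMP26} found $C_{10}$-free graphs whose $C_8$-free subgraphs have a vanishing proportion of the edges.

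We therefore discard walks instead of edges, in the spirit of Faudree--Simonovits~\cite{FS83}. The new ingredient is Proposition~\ref{PROP:main}. It states that, once the degrees are bounded, a negligible set of walks of length $k$ can be removed so that at most $(k-1)^{\lfloor k/2\rfloor}$ remain between any two vertices.

Section~\ref{SEC:prelim} collects the tools that we need. The regularization is carried out in Section~\ref{SEC:reg}, and Proposition~\ref{PROP:main} is proved in Section~\ref{SEC:walks}. We deduce Theorems~\ref{THM:bipartite}, \ref{THM:general} and~\ref{THM:hexagon} in Sections~\ref{SEC:bip}, \ref{SEC:gen} and~\ref{SEC:hex}, and finish with some problems in Section~\ref{SEC:remarks}.

\section{Preliminaries}\label{SEC:prelim}
A \textbf{$j$-walk} is a sequence $v_0\ldots v_j$ of vertices in which consecutive terms are adjacent. We write $w_j(G)$ for the number of $j$-walks in $G$, $N(v)$ for the neighborhood of $v$, and $\Delta(G)$ for the maximum degree. The next fact follows by repeatedly deleting vertices of degree at most $a$.

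\begin{fact}\label{FACT:core}
Let $a>0$. A graph with at most $n$ vertices and more than $an$ edges has a connected subgraph of minimum degree greater than $a$.
\end{fact}

In the following theorem, the first inequality is due to Erd\H{o}s--Simonovits~\cite{ES82} for even $k$ and to Sa\u{g}lam~\cite{Sag18} for odd $k$. The second is~\cite[Proposition~6.4]{GLMP}.

\begin{theorem}\label{THM:walks}
For every $k\ge3$ and every graph $G$ on $n$ vertices,
\begin{align*}
\left(\frac{w_k(G)}{n}\right)^{1/k}\ge\left(\frac{w_3(G)}{n}\right)^{1/3}\ge\left(\frac{\norm{G}_{3/2}}{n}\right)^{2/3}.
\end{align*}
\end{theorem}

We also need the well-known bipartite walk inequality.

\begin{fact}\label{FACT:bip-walks}
Let $G$ be a nonempty bipartite graph with parts $V_1,V_2$ of sizes $m,n$. Then at least $|G|^k/\left(m^{\lfloor(k-1)/2\rfloor}n^{\lfloor k/2\rfloor}\right)$ of its $k$-walks start in $V_1$.
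\end{fact}
\begin{proof}[Proof of Fact~\ref{FACT:bip-walks}]
Take a uniformly random edge $v_0v_1$ with $v_0\in V_1$, and continue it as a simple random walk. Every edge of this walk is uniformly distributed. The entropy of $v_0\ldots v_k$ is $\ln|G|+\sum_{i=1}^{k-1}\E[\ln d(v_i)]$. By the convexity of $x\ln x$, the $i$-th summand is at least $\ln(|G|/m)$ for even $i$ and at least $\ln(|G|/n)$ for odd $i$.
\end{proof}

For completeness, we verify the cloning construction.

\begin{proof}[Proof of Fact~\ref{FACT:clone}]
Replace each vertex in the second part of $B$ by $k-1$ copies. A $2k$-cycle in the new graph projects to a closed walk in $B$, whose edges form a tree by the girth condition. Each edge of this tree is used an even number of times. A vertex in the first part is visited at most once, so the two steps at such a vertex use the same edge. Hence the $k$ vertices of the cycle in the second part are copies of a single vertex, which is impossible.
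\end{proof}

Given a vertex $x$, let $L_i=L_i(x)$ be the set of vertices at distance $i$ from $x$, and let $L_{<i}\coloneqq L_0\cup\cdots\cup L_{i-1}$. The next two statements are standard parts of the breadth-first search method of~\cite{BS74,Ver00,Pik12}.

\begin{fact}\label{FACT:tree}
Let $G$ be $C_{2k}$-free, let $1\le i\le k-1$, and let $Y\subseteq L_i$ with $|Y|\ge2$. There are an integer $s\in[1,k-1]$ and a non-constant coloring of $Y$, which is injective if $i=1$, such that
\begin{enumerate}[label=(\roman*)]
\item\label{tree-1} any two vertices of different colors are joined by a path of length $2(k-s)$ with interior in $L_{<i}$, and
\item\label{tree-2} if a path of length $2s$ avoids $L_{<i}$ and has both ends in $Y$, then its ends have the same color.
\end{enumerate}
\end{fact}
\begin{proof}[Proof of Fact~\ref{FACT:tree}]
In a breadth-first search tree rooted at $x$, let $r$ be the deepest common ancestor of $Y$, and let $k-s$ be its distance from $L_i$. Color each $y\in Y$ by the child of $r$ on the tree path from $r$ to $y$. This gives~\ref{tree-1}, and~\ref{tree-2} follows since $G$ is $C_{2k}$-free.
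\end{proof}

\begin{proposition}\label{PROP:layer}
If $G$ is $C_{2k}$-free and $1\le i\le k-1$, then $L_i$ spans at most $4k|L_i|$ edges.
\end{proposition}
\begin{proof}[Proof of Proposition~\ref{PROP:layer}]
Otherwise $G[L_i]$ has a bipartite subgraph with more than $2k|L_i|$ edges, and hence a connected bipartite subgraph $B$ of minimum degree greater than $2k$. Apply Fact~\ref{FACT:tree} to one part $Y$ of $B$. If $u,w\in Y$ have a common neighbor $z$ in $B$, then we can greedily find a path of length $2s-1$ in $B$ that starts at $z$ and avoids $u$ and $w$. Both $u$ and $w$ have the color of its other end. Since $B$ is connected, the coloring is constant, a contradiction.
\end{proof}

\section{Regularization of $C_{2k}$-free graphs}\label{SEC:reg}
The following lemma is a version of~\cite[Lemma~3.1]{GLMP}. As in that paper, we keep the vertices of high degree and sample the others. No iteration is needed here, because the even cycle theorem can be applied to the sample.

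\begin{lemma}\label{LEMMA:reg}
Let $k\ge3$, $1\le p<\frac{k}{k-1}$ and $\varepsilon>0$. There is a constant $K>0$ such that every $C_{2k}$-free graph $G$ on $n$ vertices has a spanning subgraph $H$ with
\begin{align*}
\Delta(H)\le Kn^{1/k}\quad\text{and}\quad\norm{H}_p^{1/p}\ge\norm{G}_p^{1/p}-\varepsilon n^{1/p+1/k}.
\end{align*}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{LEMMA:reg}]
Order the vertices so that their degrees satisfy $d_1\ge\cdots\ge d_n$, and let $U_i$ consist of the first $i$ vertices. At least $id_i/2$ edges meet $U_i$. If $W$ is a uniformly random $i$-set of vertices, then each of these edges lies in $U_i\cup W$ with probability at least $i/n$. Hence $i^2d_i/(2n)\le100k(2i)^{1+1/k}$, which gives
\begin{align*}
d_i\le An\,i^{1/k-1},\quad\text{where}\quad A\coloneqq800k.
\end{align*}
Let $\gamma\coloneqq1-p(1-1/k)\in(0,1)$, let $\eta\in(0,1)$ be small, and put $u\coloneqq\lfloor\eta n\rfloor$. Let $R$ consist of the edges meeting $U_u$, and let $H\coloneqq G\setminus R$. Then $\Delta(H)\le d_{u+1}\le A\eta^{1/k-1}n^{1/k}$. Also,
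\begin{align*}
\norm{R}_p\le\sum_{i\le u}d_i^p+d_{u+1}^{p-1}\sum_{i\le u}d_i\le2\sum_{i\le u}d_i^p\le\frac{2A^p\eta^\gamma}{\gamma}\,n^{1+p/k}.
\end{align*}
For small $\eta$ this is at most $\varepsilon^pn^{1+p/k}$, and the lemma follows from Minkowski's inequality.
\end{proof}

\section{Typical walks in $C_{2k}$-free graphs}\label{SEC:walks}
We treat general and bipartite graphs together. Let $G$ be a graph with sets $V_1,V_2$ and numbers $D_1,D_2$ such that either $V_1,V_2$ form a bipartition of $G$, or $V_1=V_2=V(G)$ and $D_1=D_2$. We say that $G$ is \textbf{$(M,D_1,D_2)$-capped} if, for $i\in\{1,2\}$, every vertex in $V_i$ has degree at most $D_i$ and $|V_i|D_i\le M$. The \textbf{cap} of $v\in V_i$ is $D(v)\coloneqq D_i$.

\begin{proposition}\label{PROP:main}
For every $k\ge3$ there are constants $A_k$ and $\delta_0$ with the following property. Let $G$ be a $C_{2k}$-free $(M,D_1,D_2)$-capped graph with $\delta\coloneqq\min\{D_1,D_2\}\ge\delta_0$. Then some of its $k$-walks can be declared good so that
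\begin{enumerate}[label=(\roman*)]
\item\label{main-1} all but at most $A_k\delta^{-1/3}MD_1^{\lfloor(k-1)/2\rfloor}D_2^{\lfloor k/2\rfloor}$ of the $k$-walks starting in $V_1$ are good, and
\item\label{main-2} for all vertices $x$ and $z$, at most $(k-1)^{\lfloor k/2\rfloor}$ good $k$-walks go from $x$ to $z$.
\end{enumerate}
\end{proposition}

Throughout this section, $G$ is as in Proposition~\ref{PROP:main}, $\delta$ is sufficiently large, and implied constants depend only on $k$. Let
\begin{align*}
q\coloneqq k-1,\quad\xi\coloneqq\delta^{-1/3},\quad\text{and}\quad t\coloneqq\lceil9k/\xi\rceil,
\end{align*}
noting that $t^2/\delta=O(\xi)$.

Two distinct vertices $v,v'$ are \textbf{twins} if they have at least $\xi D(v)$ common neighbors. This relation is symmetric, since vertices with a common neighbor have the same cap. Twins have at least $\delta^{2/3}>4k$ common neighbors, which yields the following fact.

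\begin{fact}\label{FACT:twins}
The following statements hold.
\begin{enumerate}[label=(\roman*)]
\item\label{twins-1} No vertex has $k$ neighbors that are pairwise twins.
\item\label{twins-2} Let $uv$ be an edge of a cycle of length less than $2k$, and let $w\in N(u)$ be a twin of $v$ outside this cycle. Then the cycle can be lengthened by two, by replacing $uv$ with a path $uwcv$. The vertex $c$ can be chosen outside any given set of $2k$ vertices.
\end{enumerate}
\end{fact}

Indeed, in~\ref{twins-1} we could join the $k$ twins in a row through distinct new common neighbors and obtain a $2k$-cycle, while~\ref{twins-2} is immediate.

For an edge $uv$, call the step from $u$ to $v$ \textbf{rising} if $u$ is adjacent to a twin of $v$, and \textbf{falling} if $v$ is adjacent to a twin of $u$. The edge is \textbf{flat} if neither holds, and \textbf{double} if both hold.

\begin{lemma}\label{LEMMA:double}
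Every vertex has fewer than $t$ twins, and $G$ has $O(\xi M)$ double edges.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{LEMMA:double}]
Suppose that $T$ is a set of $t$ twins of $v$, and let $D\coloneqq D(v)$. Since $t\le\xi D/2$, the bipartite graph between $T$ and $N(v)\setminus T$ has at least $t\xi D/2>4kD$ edges and at most $2D$ vertices. By Fact~\ref{FACT:core}, it contains a path of length $2k-2$ with both ends in $N(v)$. Adding $v$ gives a $2k$-cycle, a contradiction.

Let $n\coloneqq|V(G)|\le2M/\delta$. Define a graph $\Lambda$ on the unordered pairs of twins, where two pairs are adjacent if they are disjoint and $G$ contains a perfect matching between them. This graph has at most $tn$ vertices. Suppose that it has a subgraph of minimum degree greater than $2kt$. As each vertex of $G$ lies in fewer than $t$ pairs, we can greedily find a path in $\Lambda$ consisting of $k-1$ mutually disjoint pairs. It gives two disjoint paths in $G$, each with $k-1$ vertices, whose first vertices are twins and whose last vertices are twins. Adding a new common neighbor at each end creates a $2k$-cycle. Therefore, $|\Lambda|\le2kt^2n$.

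Now let $uv$ be a double edge, with a twin $v'\in N(u)$ of $v$ and a twin $u'\in N(v)$ of $u$. If $u'=v'$, then $u$ and $v$ have a common twin, which happens for at most $t^2n$ edges. Otherwise $\{u,u'\}$ and $\{v,v'\}$ are adjacent in $\Lambda$, and each edge of $\Lambda$ arises in this way from at most four edges $uv$. So there are $O(t^2n)=O(\xi M)$ double edges.
\end{proof}

For a vertex $x$, let $\Pi_i(x)$ be the product of $i$ factors that alternate between $D_1$ and $D_2$, beginning with $D(x)$. Note that $|L_i(x)|\le\Pi_i(x)$ and that $\Pi_{i+1}(x)=\Pi_i(x)D(y)$ for $y\in L_i(x)$. The next lemma describes how typical paths from $x$ can merge.

\begin{lemma}\label{LEMMA:prune}
For every vertex $x$ there is a set $F_x$ of arcs, each being an edge of $G$ directed from $L_i(x)$ to $L_{i+1}(x)$ for some $0\le i\le k-1$, such that the following statements hold.
\begin{enumerate}[label=(\roman*)]
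\item\label{prune-1} For each $0\le i\le k-1$, there are $O(\xi\Pi_{i+1}(x))$ ordered pairs $(y,z)\notin F_x$ with $y\in L_i(x)$ and $yz\in G$.
\item\label{prune-2} For every vertex $z$, either its in-neighbors in $F_x$ are pairwise twins, or there are exactly two of them and both are joined to $z$ by flat edges. In particular, all in-degrees are at most $q$.
\item\label{prune-3} The in-neighbors of every $z\in L_2(x)$ are pairwise twins.
\end{enumerate}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{LEMMA:prune}]
We put all arcs from $x$ to $L_1$ into $F_x$. Fix $1\le i\le k-1$, write $\Pi_j\coloneqq\Pi_j(x)$, and let $D$ be the cap of the vertices in $L_i$. At most $\Pi_i$ edges join $L_i$ to $L_{i-1}$, and by Proposition~\ref{PROP:layer}, only $O(\Pi_i)$ edges lie inside $L_i$. Among the edges $yz$ with $y\in L_i$ and $z\in L_{i+1}$, we discard those for which
\begin{align}\label{equ:discard}
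\text{$y$ and $z$ are twins,}\quad\text{or}\quad\text{$z$ has a twin in $L_{i-1}$.}
\end{align}
Each condition applies to at most $t\Pi_i$ edges. So far we have lost $O(t\Pi_i)=O(\xi\Pi_{i+1})$ pairs.

Consider a star formed by the remaining edges, whose center is in $L_{i+1}$ and whose leaves are in $L_i$, no two of them being twins. We call it a \textbf{conflict} if
\begin{itemize}
\item it has three leaves, or
\item it has two leaves and one of its edges is not flat, or
\item it has two leaves and $i=1$.
\end{itemize}
Take a maximal family $\mathcal C$ of edge-disjoint conflicts, and discard their edges. Put the edges still remaining between $L_i$ and $L_{i+1}$ into $F_x$.

Statement~\ref{prune-3} is clear. For~\ref{prune-2}, suppose that $z$ has in-neighbors $y,y'$ that are not twins. By maximality, $yz$ and $y'z$ are flat, so $z$ is adjacent to no twin of $y$ or $y'$. A third in-neighbor would then give a conflict with three leaves. The bound on the in-degrees follows from Fact~\ref{FACT:twins}~\ref{twins-1}. Statement~\ref{prune-1} is a consequence of the following claim.

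\begin{claim}\label{CLAIM:conflicts}
We have $|\mathcal C|\le5k\xi D|L_i|$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{CLAIM:conflicts}]
Suppose not. As long as some leaf lies in at most $5k\xi D$ of the current conflicts, remove those conflicts. We end with a nonempty family $\mathcal C'$ in which every leaf lies in more than $5k\xi D$ conflicts. Form the graph in which two leaves are adjacent if they belong to the same member of $\mathcal C'$, and let $\Gamma$ be one of its components.

An \textbf{$\ell$-zigzag} is a path $y_0z_1y_1\ldots z_\ell y_\ell$ in $G$ with $y_0\in V(\Gamma)$ such that, for each $a$, some member of $\mathcal C'$ has center $z_a$ and has $y_{a-1},y_a$ among its leaves. The conflicts containing a given leaf $y$ have distinct centers, and their other leaves are not twins of $y$. So any vertex other than $y$ lies in at most $\xi D$ of them. Since $2k+4\le5k$, a greedy choice gives, for each $0\le\ell\le k$, an $\ell$-zigzag that starts at any prescribed vertex of $\Gamma$ and avoids any four other prescribed vertices.

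Apply Fact~\ref{FACT:tree} to $V(\Gamma)$, obtaining $s$ and a non-constant coloring. Let $u,w$ be neighbors of $v$ in $\Gamma$, through conflicts with centers $z_u,z_w$. Take an $(s-1)$-zigzag from $v$ that avoids $u,w,z_u,z_w$. By Fact~\ref{FACT:tree}~\ref{tree-2}, both $u$ and $w$ have the color of its last vertex. Thus the ends of every even walk in $\Gamma$ have the same color. It follows that $\Gamma$ is bipartite and that its two parts are the color classes. Since the ends of an $s$-zigzag have the same color, $s$ is even.

The graph $\Gamma$ has at least three vertices, so the coloring is not injective, and hence $i\ne1$. Moreover, $\Gamma$ has no triangles. So a member of $\mathcal C'$ that meets $V(\Gamma)$ is a path $yzy'$ in which, say, $yz$ is not flat. Choose a vertex $w$ that is either a twin of $y$ adjacent to $z$, or a twin of $z$ adjacent to $y$. In both cases,
\begin{align*}
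w\notin L_{<i}\cup\{y,z,y'\}.
\end{align*}
In the first case, this holds because $z\in L_{i+1}$ and $y,y'$ are not twins. In the second case, it follows from~\eqref{equ:discard}, as twins are at distance at most two.

Extend $yzy'$ by an $(s-2)$-zigzag from $y'$ that avoids $y,z,w$. Since $s-1$ is odd, the ends of the resulting $(s-1)$-zigzag have different colors. By Fact~\ref{FACT:tree}~\ref{tree-1}, it lies on a cycle of length $2k-2$ that avoids $w$. Applying Fact~\ref{FACT:twins}~\ref{twins-2} to the edge $yz$ gives a $2k$-cycle, a contradiction.
\end{proof}
This finishes the proof of Lemma~\ref{LEMMA:prune}.
\end{proof}

We call a walk of length at most $k$ \textbf{good} if it has no double edge, and each of its subwalks, read in either direction, is a directed path in $F_x$, where $x$ is the first vertex read. Subwalks and reversals of good walks are good. A good walk $v_0\ldots v_j$ satisfies $v_a\in L_a(v_0)$ for all $a$, so it is a shortest path.

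\begin{proof}[Proof of Proposition~\ref{PROP:main}~\ref{main-1}]
In a walk $v_0\ldots v_k$ starting in $V_1$, the cap $D^{(a)}$ of $v_a$ is $D_1$ for even $a$ and $D_2$ for odd $a$. If the walk is not good, then it has a subwalk $v_a\ldots v_b$ of one of two kinds. Either this subwalk is a double edge, or, read from one of its ends $x$, it is a directed path in $F_x$ followed by one step $(y,z)\notin F_x$.

By Lemma~\ref{LEMMA:prune}~\ref{prune-2}, there are at most $q^k$ directed paths from $x$ to a given $y$ in $F_x$. So for fixed $a$ and $b$, Lemma~\ref{LEMMA:double} and Lemma~\ref{LEMMA:prune}~\ref{prune-1}, summed over $x$, leave
\begin{align*}
O\Big(\xi M\prod_{a<c<b}D^{(c)}\Big)
\end{align*}
choices for the subwalk. It extends to a $k$-walk in at most $\prod_{1\le c\le a}D^{(c)}\prod_{b\le c\le k-1}D^{(c)}$ ways. Summing over $a$ and $b$ gives the desired bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PROP:main}~\ref{main-2}]
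For $1\le j\le k$, let $N_j$ be the largest number of good $j$-walks with given first and last vertices. We have to show that $N_k\le q^{\lfloor k/2\rfloor}$. Lemma~\ref{LEMMA:prune}~\ref{prune-2} gives $N_j\le q^{j-1}$.

Fix $2\le j\le k$ and vertices $x,z$, and let $\mathcal P$ be the set of good $j$-walks from $x$ to $z$, which we assume to be nonempty. If its members have a common internal vertex, then this vertex has the same position $a$ in all of them, and
\begin{align}\label{equ:cut}
|\mathcal P|\le N_aN_{j-a}\quad\text{with}\quad1\le a\le j-1.
\end{align}
Otherwise we call $\mathcal P$ a \textbf{block}. In this case, Menger's theorem, applied to the union of the members of $\mathcal P$ directed away from $x$, gives two internally disjoint directed paths from $x$ to $z$. Both have length $j$, so a block has $j<k$.

For $k=3$ and $k=4$, inequality~\eqref{equ:cut} now gives $N_3\le q$ and $N_4\le q^2$, respectively. From now on, assume that $k\ge5$, so that $q\ge4$.

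Let $P=v_0\ldots v_j\in\mathcal P$ and $1\le a\le j$. Let $f_a=f_a(P)$ be the number of vertices $v$ such that some member of $\mathcal P$ begins with $v_0\ldots v_{a-1}v$. Let $g_a=g_a(P)$ be the number of vertices $v$ such that some member of $\mathcal P$ ends with $vv_a\ldots v_j$. Note that $f_j=g_1=1$. Generating a member of $\mathcal P$ by successive uniform choices, from either end, shows that
\begin{align}\label{equ:Kraft}
\sum_{P\in\mathcal P}\frac1{f_1\cdots f_j}=\sum_{P\in\mathcal P}\frac1{g_1\cdots g_j}=1.
\end{align}
The vertices counted by $f_a$ are in-neighbors of $v_{a-1}$ in $F_z$, and those counted by $g_a$ are in-neighbors of $v_a$ in $F_x$. By Lemma~\ref{LEMMA:prune}~\ref{prune-2}, if $f_a\ge2$, then either the step from $v_{a-1}$ to $v_a$ is rising, or it is flat and $f_a=2$. A symmetric statement holds for $g_a$. Since $P$ has no double edge, we obtain
\begin{align}\label{equ:capacity}
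\begin{cases}
f_a\le q\text{ and }g_a=1,&\text{if the $a$-th step is rising},\\
f_a=1\text{ and }g_a\le q,&\text{if the $a$-th step is falling},\\
f_a\le2\text{ and }g_a\le2,&\text{if the $a$-th step is flat}.
\end{cases}
\end{align}
In every case $f_ag_a\le q$. By~\eqref{equ:Kraft} and the Cauchy--Schwarz inequality,
\begin{align*}
|\mathcal P|\,q^{-j/2}\le\sum_{P\in\mathcal P}\left(f_1\cdots f_j\,g_1\cdots g_j\right)^{-1/2}\le1.
\end{align*}
Thus $N_j\le q^{j/2}$ for all $j$, and we are done if $k$ is even.

Let $k$ be odd. We prove by induction that $N_j\le q^h$ for each $j=2h+1\le k$, the case $j=1$ being trivial. If~\eqref{equ:cut} holds, then one of $a,j-a$ is even and the other is odd, so $|\mathcal P|\le q^h$. We may therefore assume that $\mathcal P$ is a block. Let $S$ and $S'$ be the sets of second and of penultimate vertices of members of $\mathcal P$. Then $f_1=|S|$ and $g_j=|S'|$, and the two sets are disjoint since $j\ge3$.

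\begin{claim}\label{CLAIM:ends}
We have $|S|+|S'|\le k-j+3$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{CLAIM:ends}]
The two paths given by Menger's theorem form a $2j$-cycle with exactly two vertices in each of $S$ and $S'$. If $|S|\ge3$, then the vertices of $S$ are pairwise twins by Lemma~\ref{LEMMA:prune}~\ref{prune-2}, and the same holds for $S'$. Using Fact~\ref{FACT:twins}~\ref{twins-2}, with each new vertex $c$ chosen outside $S\cup S'$, we can insert the other vertices of $S$ next to $x$ and those of $S'$ next to $z$, one at a time. Each insertion adds two to the length, which can never reach $2k$. Hence $j+(|S|-2)+(|S'|-2)\le k-1$.
\end{proof}

For $P\in\mathcal P$, let
\begin{align*}
\mu(P)\coloneqq\frac1{f_2\cdots f_{j-1}}+\frac1{g_2\cdots g_{j-1}}.
\end{align*}
By~\eqref{equ:Kraft}, we have $\sum_{P\in\mathcal P}\mu(P)=|S|+|S'|$.

\begin{claim}\label{CLAIM:weight}
Every $P\in\mathcal P$ satisfies $\mu(P)\ge q^{1-h}$.
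\end{claim}
\begin{proof}[Proof of Claim~\ref{CLAIM:weight}]
Among steps $2,\ldots,j-1$, let $\alpha$ be rising, $\beta$ falling and $\gamma$ flat, so that $\alpha+\beta+\gamma=2h-1$. By~\eqref{equ:capacity}, we have $\mu(P)\ge2^{-\gamma}(q^{-\alpha}+q^{-\beta})$. If $\gamma$ is even, then $\min\{\alpha,\beta\}\le h-1-\gamma/2$, and the claim follows from $2^{-\gamma}\ge q^{-\gamma/2}$. If $\gamma$ is odd, then the AM--GM inequality gives
\begin{align*}
\mu(P)\ge2^{1-\gamma}q^{-(\alpha+\beta)/2}\ge q^{(1-\gamma-\alpha-\beta)/2}=q^{1-h},
\end{align*}
as required.
\end{proof}

The two claims imply that $|\mathcal P|\le(k-j+3)q^{h-1}$, which is at most $q^h$ when $j\ge5$. When $j=3$, they give $|\mathcal P|\le k$, and equality would force $1/f_2+1/g_2=1$, that is, $f_2=g_2=2$, for every $P$. Then $|\mathcal P|=2|S|$ would be even, whereas $k$ is odd. Therefore $|\mathcal P|\le k-1=q$, and the induction is complete.
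\end{proof}

\section{Proof of Theorem~\ref{THM:bipartite}}\label{SEC:bip}
We cap the degrees on both sides and compare Proposition~\ref{PROP:main} with Fact~\ref{FACT:bip-walks}. Note that~\eqref{equ:NV} holds for all $m$ and $n$, since $\Psi_k(n,m)\le\Psi_k(m,n)$ when $m\ge n$.

\begin{proof}[Proof of Theorem~\ref{THM:bipartite}]
Choose $\eta>0$ small in terms of $k$ and $\varepsilon$, then $K$ large, and finally $C$ large. Let $\Psi\coloneqq\Psi_k(m,n)$. Suppose that $G$ is a $C_{2k}$-free bipartite graph with parts $V_1,V_2$ of sizes $m,n$ and with
\begin{align*}
e\coloneqq|G|>(c_k+\varepsilon)\Psi+C(m+n).
\end{align*}
Let $D_1\coloneqq Ke/m$ and $D_2\coloneqq Ke/n$. At most $|V_i|/K$ vertices of $V_i$ have degree greater than $D_i$. Both exponents in $\Psi_k$ are at least $1/2$, so by~\eqref{equ:NV}, these vertices meet at most
\begin{align*}
4k\left(K^{-1/2}\Psi+m+n\right)\le4k\left(K^{-1/2}+C^{-1}\right)e\le\eta e
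\end{align*}
edges in total. Deleting these edges leaves a $(Ke,D_1,D_2)$-capped graph $H$, and $\min\{D_1,D_2\}\ge C$.

Let $Q\coloneqq e^k/\left(m^{\lfloor(k-1)/2\rfloor}n^{\lfloor k/2\rfloor}\right)$. By Fact~\ref{FACT:bip-walks}, at least $(1-\eta)^kQ$ of the $k$-walks in $H$ start in $V_1$. By Proposition~\ref{PROP:main}~\ref{main-1}, at most $A_kC^{-1/3}K^kQ\le\eta Q$ of them are not good. The number $Z$ of possible pairs of ends is $mn$ for odd $k$ and $m^2$ for even $k$. In both cases $Q/Z=(e/\Psi)^k$. So Proposition~\ref{PROP:main}~\ref{main-2} gives
\begin{align*}
\left((1-\eta)^k-\eta\right)(e/\Psi)^k\le c_k^k,
\end{align*}
which contradicts $e>(c_k+\varepsilon)\Psi$ when $\eta$ is small.

For the lower bounds we use generalized polygons (see~\cite{VM98}). Let $k=2h+1$. The incidence graph $B$ of a generalized $(k+1)$-gon of order $(a,b)$ has girth $2k+2$. With $g\coloneqq1+ab+\cdots+(ab)^h$, its parts have sizes $m_0=(1+a)g$ and $n_0=(1+b)g$, and $|B|=(1+a)(1+b)g$. As $a,b\to\infty$, we have $|B|=(1+o(1))\Psi_k(m_0,n_0)$ and $m_0+n_0=o(|B|)$. By Fact~\ref{FACT:clone},
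\begin{align*}
\ex(m_0,(k-1)n_0,C_{2k})\ge(c_k-o(1))\Psi_k(m_0,(k-1)n_0).
\end{align*}
Generalized quadrangles and hexagons of order $(a,a)$ exist for every prime power $a$, and generalized octagons of order $(a,a^2)$ exist whenever $a$ is an odd power of $2$. Hence $c_k$ is best possible for $k\in\{3,5,7\}$.

Finally, $c_5\Psi_5(m,4m)=4m^{6/5}$, so $\ex(m,4m,C_{10})\le(4+o(1))m^{6/5}$. Let $a$ be the largest prime with $(1+a)(1+a^2+a^4)\le m$. The Prime Number Theorem gives $a=(1+o(1))m^{1/5}$. Applying Fact~\ref{FACT:clone} to the hexagon of order $(a,a)$ and adding isolated vertices yields the matching lower bound.
\end{proof}

\section{Proof of Theorem~\ref{THM:general}}\label{SEC:gen}
Here Lemma~\ref{LEMMA:reg} provides the caps.

\begin{proof}[Proof of Theorem~\ref{THM:general}]
Fix $\varepsilon>0$. Let $G$ be a $C_{2k}$-free graph on $n$ vertices, and let $H$ and $K$ be given by Lemma~\ref{LEMMA:reg}. With $D\coloneqq Kn^{1/k}$, the graph $H$ is $(nD,D,D)$-capped. By Proposition~\ref{PROP:main},
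\begin{align*}
w_k(H)\le c_k^kn^2+A_kD^{-1/3}nD^k=\left(c_k^k+o(1)\right)n^2.
\end{align*}
Since $p<\frac k{k-1}\le\frac32$, the power mean inequality and Theorem~\ref{THM:walks} give
\begin{align*}
\left(\frac{\norm{H}_p}{n}\right)^{1/p}\le\left(\frac{\norm{H}_{3/2}}{n}\right)^{2/3}\le\left(\frac{w_k(H)}{n}\right)^{1/k}\le(c_k+o(1))n^{1/k}.
\end{align*}
Thus $\norm{G}_p^{1/p}\le(c_k+\varepsilon+o(1))n^{1/p+1/k}$, and $\varepsilon$ was arbitrary. The bound on $\ex(n,C_{2k})$ follows from $\norm{G}_1=2|G|$.
\end{proof}

\section{Proof of Theorem~\ref{THM:hexagon}}\label{SEC:hex}
For Theorem~\ref{THM:general} to be tight when $k=3$, almost every $3$-walk must share its ends with another one. This forces the graph to be nearly bipartite, and then only about half of the pairs can be ends of $3$-walks. We quantify this by giving weights to the walks.

\begin{proof}[Proof of Theorem~\ref{THM:hexagon}]
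By Lemma~\ref{LEMMA:reg} with $p=1$, it suffices to bound $e\coloneqq|G|$ for an $n$-vertex $C_6$-free graph $G$ with $\Delta(G)\le Kn^{1/3}$, where $K$ is fixed. We may assume that $e\ge n^{4/3}/2$. We use the definitions of Section~\ref{SEC:walks} with $D_1=D_2=Kn^{1/3}$ and $M=nD_1$, so all but $o(n^2)$ of the $3$-walks are good.

Orient the flat and double edges arbitrarily, and orient every other edge in its rising direction. A \textbf{peak} of a walk is an internal position whose vertex is the head of both adjacent edges of the walk. A $3$-walk $P$ has at most one peak. Let $\kappa(P)\in\{0,1\}$ be its number of peaks.

\begin{claim}\label{CLAIM:peak}
For all $x$ and $z$, the sum of $2^{-\kappa(P)}$ over the good $3$-walks $P$ from $x$ to $z$ is at most $1$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{CLAIM:peak}]
There are at most two such walks. If there are two, then they share an internal vertex, since $G$ is $C_6$-free. By symmetry, let them be $xyvz$ and $xy'vz$. By Lemma~\ref{LEMMA:prune}~\ref{prune-3}, the vertices $y$ and $y'$ are twins. So all four steps from $\{x,v\}$ to $\{y,y'\}$ are rising, and both walks have a peak.
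\end{proof}

We ignore isolated vertices. Let $\pi(v)\coloneqq d(v)/(2e)$, let $\theta(v)$ be the proportion of edges at $v$ whose head is $v$, and let $\sigma\coloneqq2\theta-1\in[-1,1]$. Then $\E_\pi[\sigma]=0$. Put $\rho\coloneqq\E_\pi[\sigma^2]$, and let $\mathbf P=X_0X_1X_2X_3$ be the simple random walk with initial distribution $\pi$. Given $X_i$, its two neighbors on the walk are independent and uniform in $N(X_i)$. Hence
\begin{align}\label{equ:peaks}
\E[\kappa(\mathbf P)]=2\,\E_\pi[\theta^2]=\frac{1+\rho}2.
\end{align}

\begin{claim}\label{CLAIM:correlation}
We have $\E[\sigma(X_0)\sigma(X_3)]\le(3-5\rho)/4$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{CLAIM:correlation}]
Let $u$ and $v$ be the tail and the head of a uniformly random edge. Then $\E[\sigma(v)]=\E_\pi[2\theta\sigma]=\rho$, and similarly $\E[\sigma(u)]=-\rho$. Taking expectations in $(1+\sigma(u))(1-\sigma(v))\ge0$ gives $\E[\sigma(u)\sigma(v)]\le1-2\rho$.

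The transition operator $T$ of the walk is self-adjoint on $L^2(\pi)$, and its spectrum lies in $[-1,1]$, where $4y^3\le3y+1$. Therefore,
\begin{align*}
4\,\E[\sigma(X_0)\sigma(X_3)]=4\langle\sigma,T^3\sigma\rangle\le3\langle\sigma,T\sigma\rangle+\rho\le3-5\rho,
\end{align*}
as required.
\end{proof}

Let $b\coloneqq\frac25\ln2$, and give a $3$-walk $P$ from $x$ to $z$ the weight
\begin{align*}
\omega(P)\coloneqq2^{-\kappa(P)}\,\pi(x)\pi(z)\exp\left(-b\,\sigma(x)\sigma(z)\right).
\end{align*}
Each weight is $O(n^{-2})$, so the walks that are not good have total weight $o(1)$. If $x$ and $z$ are drawn independently from $\pi$, then $\sigma(x)\sigma(z)$ lies in $[-1,1]$ and has mean zero. By Claim~\ref{CLAIM:peak} and convexity,
\begin{align}\label{equ:weight-upper}
\sum_P\omega(P)\le\sum_{x,z}\pi(x)\pi(z)\exp\left(-b\,\sigma(x)\sigma(z)\right)+o(1)\le\cosh b+o(1).
\end{align}

The entropy of $\mathbf P$ is $\ln(2e)+2\,\E_\pi[\ln d]$, and $\E_\pi[\ln d]\ge\ln(2e/n)$. So Jensen's inequality, \eqref{equ:peaks} and Claim~\ref{CLAIM:correlation} give
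\begin{align*}
\ln\sum_P\omega(P)
&\ge\ln(2e)+2\,\E_\pi[\ln d]+\E[\ln\omega(\mathbf P)]\\
&\ge4\,\E_\pi[\ln d]-\ln(2e)-\frac{1+\rho}2\ln2+\frac{5\rho-3}4\,b
\ \ge\ \ln\frac{(2e)^3}{n^4}-\frac45\ln2.
\end{align*}
Together with~\eqref{equ:weight-upper}, this shows that
\begin{align*}
\frac{(2e)^3}{n^4}\le2^{4/5}\cosh b+o(1)=2^{1/5}+2^{-3/5}+o(1),
\end{align*}
and Theorem~\ref{THM:hexagon} follows.
\end{proof}

\section{Concluding remarks}\label{SEC:remarks}
The constructions that match Theorem~\ref{THM:bipartite} have parts of unequal sizes. For equal parts, Fact~\ref{FACT:clone} would need graphs close to the Moore bound whose parts have ratio $k-1$, and we do not know whether these exist. The balanced problem thus remains open, as does the problem for general graphs.

\begin{problem}\label{PROB:balanced}
Determine the asymptotics of $\ex(n,n,C_{2k})$ and $\ex(n,C_{2k})$ for $k\in\{3,5\}$.
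\end{problem}

The second alternative in Lemma~\ref{LEMMA:prune}~\ref{prune-2} does occur. Wenger's $C_{10}$-free point--line incidence graphs~\cite{Wen91} contain no $C_4$, and hence no twins, yet each path of length four between two points extends to a parallelogram. It would be interesting to know whether such configurations alone can beat the Moore bound.

\begin{problem}\label{PROB:C4}
Is it true that $\ex(n,\{C_4,C_{2k}\})\le\left(\frac12+o(1)\right)n^{1+1/k}$ for every $k\ge3$?
\end{problem}

\end{document}
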